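\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{open}[theorem]{Open Problem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Metric Approximations of Euclidean Space\\ by Weighted Grids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A weight function $w$ on the edges of the nearest-neighbor grid $\Z^d$ is {\em uniform} if its values lie between two positive constants. We show that for every $d\ge2$ there is a uniform $w$ whose shortest path metric satisfies $d_w(p,q)=|p-q|+O(1)$ for all $p,q\in\Z^d$, where $|\cdot|$ is the Euclidean norm. For $d=2$ this is an optimal solution of the squishy grid problem, in which the best error known was $O(|p-q|^{8/9})$. For $d\ge3$ it answers a question of Burago and Ivanov, and the same holds for every smooth, positively curved norm. We also show that on $\Z^2$ uniform integer weights must incur at least a logarithmic error.
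\end{abstract}

\section{Introduction}
Imagine a city whose streets form the grid $\Z^d$, and in which we may decide how long it takes to walk each block. Can we make the travel time between any two corners agree with their Euclidean distance? Formally, we assign weights $w$ to the edges and compare the shortest path metric $d_w(p,q)$ with $|p-q|$. Unit weights yield the $\ell_1$ metric. It is well known that all periodic weights yield, at large scales, a polyhedral norm, so that their error is linear in the distance.

Questions of this kind go back to Pach, Pollack and Spencer \cite{PPS}; see also the survey \cite{Be}. Radin and Sadun \cite{RS} showed that distances along the pinwheel tiling are Euclidean up to a factor $1+o(1)$, and Pach and Tardos \cite{PT} recently obtained quantitative bounds for related subdivision graphs. The problem for the grid $\Z^2$ itself was named the {\em squishy grid problem} by Cai, Chen, Du, Filtser, Pettie and Skora \cite{CCD}. They achieve an error of $O(|p-q|^{8/9})$, which to our knowledge is the best bound so far.

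More is known if edges may cross. Burago and Ivanov \cite{BI} constructed a non-planar graph of bounded degree, with weights between two positive constants, that approximates $\R^2$ up to an additive constant. Their argument is two-dimensional, and they left open whether $\R^3$ can be approximated in this sense by any graph at all.

We settle both problems. We prove that for every $d\ge 2$ the edges of $\Z^d$ can be given weights between two positive constants so that
\[d_w(p,q)=|p-q|+O(1)\qquad\text{for all }p,q\in\Z^d.\]
In particular, $\R^d$ is at finite Gromov--Hausdorff distance from a weighted grid. The plane is treated in Section~\ref{sec:plane}. In Section~\ref{sec:high} we treat $d\ge3$, for all smooth norms of positive curvature. Finally, in Section~\ref{sec:lower} we show that on $\Z^2$ real weights are needed: bounded positive integer weights have error $\Omega(\log n)$ on distances up to $n$.

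Our construction shares its use of group invariance with one of Cizma and Linial \cite{CL}, who ask how well a consistent path system can be approximated by a metric. They work with path systems and metrics on a Cayley graph that are {\em invariant} under the group. A path is then just a word in the generators, and its length is determined by one number per generator. They prescribe the paths that matter and complete the rest of the graph in a harmless way. They use this to construct systems that are far from metric, whereas our goal is the opposite. Since full invariance is too much to ask here, we use invariance under a subgroup of rank $d-1$ and combine finitely many such structures.

For $d=2$ an invariant structure of this kind is the layered graph of \cite{BI}, and its geodesics follow the rule that Christ, P\'alv\"olgyi and Stojakovi\'c \cite{CPS} use for consistent digital segments. What is new in the plane is that three such structures can share the edges of one planar graph without disturbing each other. In higher dimensions the new ingredients are a decomposition of the norm into piecewise linear functions with integer slopes, and a way to sample these functions with bounded total error.

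\section{Definitions and Background}\label{sec:background}
We view $\Z^d$ as the Cayley graph with generators $\pm e_1,\dots,\pm e_d$. A weight function on a graph is {\em uniform} if its values lie between two positive constants. We write $\|\cdot\|$ for the norm that is being approximated. Implicit constants may depend on the dimension, the norm and the construction, but never on the points, paths or intervals under consideration.

It is convenient to work first with graphs other than the grid.

\begin{definition}
A {\em network} is a graph of bounded degree with uniform weights, whose vertices have positions in $\R^d$, such that adjacent vertices are at bounded distance and every unit ball contains a bounded number of vertices. A network
\begin{enumerate}
\item is {\em sound} if every path from $p$ to $q$ weighs at least $\|q-p\|-O(1)$;
\item {\em covers} a set $V\subset\R^d$ if for all $p\in\R^d$ and $v\in V$ there is a path of weight at most $\|v\|+O(1)$ whose ends are within distance $O(1)$ of $p$ and $p+v$;
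\item is {\em well drawn} if its degrees are at most $4$ and, when edges are drawn as straight segments, the following are bounded away from $0$: the distances between vertices, between a vertex and a non-incident edge, and between edges with no common end, and the angles between edges with a common end.
\end{enumerate}
\end{definition}

Note that a disjoint union of finitely many sound networks is sound, and covers the union of the sets that they cover.

\begin{lemma}\label{lem:grid}
Suppose that some sound network covers $\R^d$. If $d=2$, suppose also that it is well drawn. Then $\Z^d$ has uniform weights $w$ with $d_w(p,q)=\|p-q\|+O(1)$.
\end{lemma}

\begin{proof}
{\bf 1.} We first show that for $d\ge3$ the network can be made well drawn. Let $r$ be a third of the infimum of the weights. Consider a vertex $v$ of degree $k\ge2$. For each edge $e$ at $v$ take a rooted tree with $k-1$ leaves, at most two children per node, and positive weights such that every leaf is at distance $r$ from the root. Identify leaves in pairs so that every two of these $k$ trees share one leaf. Attach $e$ to the root of its tree instead of $v$, and reduce its weight by $r$. Any two roots are at distance exactly $2r$, so the network remains sound and covering. Its degrees are now at most $3$.

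Next go over the vertices one at a time, and move each by at most $1$ so that it is $\varepsilon$-far from the affine span of any three or fewer earlier vertices within a large constant distance. There are boundedly many such spans and their dimension is at most $2<d$, so this is possible for a small constant $\varepsilon$. Any four or fewer nearby vertices now belong, up to translation, to a compact family of affinely independent configurations. Hence the network is well drawn.

{\bf 2.} We now embed a subdivision of a well drawn network in the grid. Choose a large constant $L$ and a much larger constant $M$. Multiply all positions and weights by $M$, round the positions to $\Z^d$, and surround each vertex by a grid box of radius $L$. Outside the boxes replace each edge by a grid path of bounded length that stays within distance $d$ of its segment. These paths are disjoint, and the at most four of them that reach a given box do so at points that are far apart. Inside the box, join these points to the center by paths that share only the center. This is possible by Menger's theorem, since deleting three vertices other than the center can separate from the center only vertices that are close to a deleted one.

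Divide the weight of each edge equally among the grid edges that replace it. We obtain a subgraph $\Gamma$ of the grid that is a sound network, say with additive constant $C$, and covers $\R^d$.

{\bf 3.} Give all other edges of the grid the weight $C+\max_i\|e_i\|$. A path from $p$ to $q$ that uses $k$ such edges has at most $k+1$ pieces in $\Gamma$, so it weighs at least $\|p-q\|-C$. The upper bound holds because $\Gamma$ covers $\R^d$ and all weights are bounded.
\end{proof}

\subsection{Group Invariant Weights}
Let $D=d-1$. A {\em layered graph} has vertex set $\Z\times\Z^D$. For each $t\in\Z$ it has a finite set of {\em letters} $M_t\subset\Z^D$, and for $m\in M_t$ every vertex $(t,y)$ is joined to $(t+1,y+m)$ by an edge of weight $b_{t,m}$. These weights are invariant under the group $\Z^D$. As in \cite{CL}, a path along which $t$ increases is given by a word $(m_t)_{t\in I}$, where $I$ is an interval, and its weight depends only on this word.

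For $u\in\R^D$ define
\[h_t(u)=\min_{m\in M_t}\big(b_{t,m}-\ip{m}{u}\big),\qquad \Phi_u(t,y)=\ip{u}{y}+\sum_{k<t}h_k(u).\]
Here and below $\sum_{k<t}$ stands for $\sum_{0\le k<t}$ if $t\ge0$, and for $-\sum_{t\le k<0}$ if $t<0$. A letter that attains the minimum is called {\em $u$-optimal}. The following is immediate.

\begin{observation}\label{obs:potential}
Along the edge from $(t,y)$ to $(t+1,y+m)$ the function $\Phi_u$ grows by at most $b_{t,m}$, with equality if and only if $m$ is $u$-optimal.
\end{observation}

Thus our task is to control the sums $\sum_{t\in I}h_t(u)$ up to a constant, for all $u$ and $I$ at once.

\section{Upper Bounds in the Plane}\label{sec:plane}
In this section the norm is Euclidean.

\begin{theorem}\label{thm:plane}
There are uniform weights $w$ on $\Z^2$ such that $d_w(p,q)=|p-q|+O(1)$ for all $p,q\in\Z^2$.
\end{theorem}

The heart of the proof is an explicit weighting of the triangular lattice. Its edges are parallel to the unit vectors $a$, $b$ and $c=b-a$, at angles $0^\circ$, $60^\circ$ and $120^\circ$. The lattice lines in each of the three directions cut the plane into strips. Label the consecutive strips in each direction by the numbers
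\[\xi_t=\psi\big(4\dist(t\sqrt2,\Z)-1\big),\quad t\in\Z,\qquad\text{where }\ \psi(v)=\frac{v}{2\sqrt{3+v^2}}.\]
Note that $|\xi_t|\le\frac14$. We use the letters $x$, $y$, $z$ for labels of strips parallel to $c$, $a$, $b$ respectively. Every edge crosses two strips, and we weigh it, according to its direction, by
\begin{equation}\label{eq:weights}
w_a=1+z-x,\qquad w_b=1+x-y,\qquad w_c=1+y-z.
\end{equation}
In words, an edge gains the label of the strip that makes an angle of $+60^\circ$ with it, and loses the label of the strip at $-60^\circ$. All weights lie in $[\frac12,\frac32]$.

\begin{lemma}\label{lem:triangular}
With the weights \eqref{eq:weights}, the distance between any two vertices $p,q$ of the triangular lattice is $|p-q|+O(1)$.
\end{lemma}

What we need from the labels is the following. It is a variant of the one-dimensional estimate in \cite{BI}. Put $H(s)=\frac{\sqrt3}{2}\sqrt{1-4s^2}$.

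\begin{lemma}\label{lem:labels}
For every finite interval $I\subset\Z$ and every $|s|\le\frac14$,
\[\sum_{t\in I}\big(1-|s-\xi_t|\big)=|I|\,H(s)+O(1),\qquad \sum_{t\in I}\xi_t=O(1).\]
\end{lemma}

\begin{proof}
The second estimate is the case $s=\frac14$ of the first. Let
\[g_s(\theta)=1-\big|s-\psi(4\dist(\theta,\Z)-1)\big|.\]
The function $\psi$ is an increasing bijection from $[-1,1]$ to $[-\frac14,\frac14]$, and its inverse is $-H'$. Therefore the derivative of $\int_0^1g_s$ with respect to $s$ is $-\psi^{-1}(s)=H'(s)$. At $s=\frac14$ both the integral and $H$ equal $\frac34$. So $\int_0^1g_s=H(s)$.

The periodic function $g_s$ is continuous and consists of at most four smooth pieces per period, whose first two derivatives are bounded independently of $s$. Hence its $k$-th Fourier coefficient is $O(k^{-2})$. Summing geometric series gives
\[\Big|\sum_{t\in I}g_s(t\sqrt2)-|I|H(s)\Big|\le O\Big(\sum_{k\ge1}\frac{1}{k^2\dist(k\sqrt2,\Z)}\Big).\]
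Recall that $\dist(k\sqrt2,\Z)=\Omega(1/k)$. So for $2^{j-1}\le k<2^j$ the points $k\sqrt2 \bmod 1$ are at distance $\Omega(2^{-j})$ from each other and from $0$. These $k$ contribute $O(j2^{-j})$, and the series converges.
\end{proof}

\begin{proof}(Lemma~\ref{lem:triangular})
The rule \eqref{eq:weights} is symmetric under rotation by $60^\circ$, and Lemma~\ref{lem:labels} is unaffected by reversing the sequence. So we may assume that $q-p$ lies in the cone spanned by $a$ and $b$.

Write $(i,j)$ for the vertex $ia+jb$, and index the strips so that the edges from $(i,j)$ in directions $a$ and $b$ weigh $1+z_i-x_{i+j}$ and $1+x_{i+j}-y_j$. Without the terms $z_i$ and $y_j$ these edges form a layered graph, invariant under translation by $c$, with $h_t(s)=1-|s-x_t|$. The point is that the remaining terms contribute the same amount to all $(a,b)$-words with given ends. So for $|s|\le\frac14$ we define
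\[\Phi_s(i,j)=s(j-i)+\sum_{t<i+j}\big(1-|s-x_t|\big)+\sum_{t<i}z_t-\sum_{t<j}y_t .\]
Its increments along the three kinds of edges are
\[\Delta_a=1-|s-x|-s+z,\qquad \Delta_b=1-|s-x|+s-y,\qquad \Delta_c=2s-y-z.\]
We have $\Delta_a,\Delta_b\ge0$, and
\begin{equation}\label{eq:slack}
w_a-\Delta_a=2\max(s-x,0),\qquad w_b-\Delta_b=2\max(x-s,0).
\end{equation}
Also $w_c-\Delta_c=1+2y-2s\ge0$ and $w_c+\Delta_c=1+2s-2z\ge0$. Consequently every path from $p$ to $q$ weighs at least $\Phi_s(q)-\Phi_s(p)$.

Let $u_s$ be the vector with $\ip{u_s}{a}=H(s)-s$ and $\ip{u_s}{b}=H(s)+s$. For $s=\frac12\sin\theta$ this is the unit vector at angle $30^\circ+\theta$, so $u_s$ ranges over all unit vectors between $a$ and $b$. By Lemma~\ref{lem:labels},
\[\Phi_s(q)-\Phi_s(p)=\ip{u_s}{q-p}+O(1).\]
Taking $u_s$ parallel to $q-p$ proves the lower bound.

For the upper bound write $q-p=ka+lb$. There are $k+l$ strips parallel to $c$ between $p$ and $q$. Cross the $l$ strips with the smallest labels in direction $b$, and the others in direction $a$. Choose $s$ so that $x\le s$ on the former and $x\ge s$ on the latter. By \eqref{eq:slack} this path weighs exactly $\Phi_s(q)-\Phi_s(p)\le|q-p|+O(1)$.
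\end{proof}

It remains to reduce the degrees from $6$ to $4$ while keeping the weights positive.

\begin{proof}(Theorem~\ref{thm:plane})
The number $|\xi_t|$ is close to $\frac14$ only when $t\sqrt2$ is close to $\frac12\Z$. Hence there is $0<\kappa\le\frac18$ such that no two adjacent parallel strips both have labels of absolute value greater than $\frac14-\kappa$.

Call a corner of a lattice triangle {\em flat} if the total weight of its two sides exceeds the weight of the opposite side by less than $2\kappa$. We claim that there is at most one flat corner at each vertex $v$. By \eqref{eq:weights} every triangle has perimeter $3$, so the side opposite a flat corner weighs more than $\frac32-\kappa$. This side gains a label greater than $\frac14-\kappa$ and loses a label smaller than $-\frac14+\kappa$. Suppose that $v$ has two flat corners. If their opposite sides are not parallel, then in one of the three directions one side gains a label and the other loses one, and these labels have opposite signs. If the sides are parallel, then the two triangles are symmetric about $v$ and share no strip. In both cases we find two distinct parallel strips that contain $v$ and have labels of absolute value greater than $\frac14-\kappa$, a contradiction.

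There are two ways to group the six edges at $v$ into three pairs of consecutive edges. Choose one in which no pair forms a flat corner. Replace $v$ by a triangle with edges of weight $\varepsilon=\kappa/2$, attach each pair to its own vertex of this triangle, and reduce the weight of each of the six edges by $\varepsilon/2$. Place the new vertices on the bisectors of the pairs, at distance $\frac1{10}$ from $v$. Doing this at all vertices yields a well drawn network.

The cheapest passage through $v$ costs what it did before, except that a turn between two paired edges saves $\varepsilon$. In particular the network covers $\R^2$. To see that it is sound, consider a walk $P$ in the triangular lattice with $N(P)$ turns between paired edges. Replace the two edges of one such turn by the third side of their triangle. This lowers $w(P)$ by at least $2\kappa$ and lowers $N(P)$ by at most $3$, so $w(P)-\varepsilon N(P)$ does not increase. Each replacement removes an edge, and eventually $N(P)=0$. So $w(P)-\varepsilon N(P)$ is at least the distance between the ends of $P$ in the triangular lattice. Soundness follows from Lemma~\ref{lem:triangular}, and the theorem from Lemma~\ref{lem:grid}.
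\end{proof}

\section{Upper Bounds in Higher Dimensions}\label{sec:high}
Call a norm {\em round} if the unit sphere of its dual norm is a $C^\infty$ hypersurface with positive principal curvatures. The Euclidean norm is round.

\begin{theorem}\label{thm:high}
For every round norm on $\R^d$, $d\ge3$, there are uniform weights $w$ on $\Z^d$ such that $d_w(p,q)=\|p-q\|+O(1)$ for all $p,q\in\Z^d$.
\end{theorem}

There is now enough room to treat different directions separately.

\begin{lemma}\label{lem:cone}
For a round norm and every $v_0\ne0$ there is a sound network that covers an open cone containing $v_0$.
\end{lemma}

Finitely many of these cones cover $\R^d\setminus\{0\}$, so Theorem~\ref{thm:high} follows from Lemmas~\ref{lem:cone} and~\ref{lem:grid}. The network will be a layered graph, and the next lemma supplies its layers. Let $\cL$ be the set of the linear forms $u_i$ and $u_i-u_j$ $(i<j)$ on $\R^D$, and let $Q(u)=\sum_{\ell\in\cL}\ell(u)^2$.

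\begin{lemma}\label{lem:layers}
Let $U\subset\R^D$ be a compact convex neighborhood of $0$. Let $f:U\to\R$ be convex, smooth near $0$, with $f(u)=Q(u)+O(|u|^3)$. There are arbitrarily large $T$ for which there exist
\begin{enumerate}
\item a function $g\le f$ on $U$ that coincides with $f$ near $0$, and
\item functions $F_t(u)=\max_{m\in M_t}(\ip{m}{u}-a_{t,m})$ for $t\in\Z$, where $|a_{t,m}|\le1$ and all $M_t$ lie in a finite subset of $\Z^D$ that depends only on $D$,
\end{enumerate}
such that $\sum_{t\in I}F_t(u)=|I|\,T g(u)+O(1)$ for all $u\in U$ and all finite intervals $I\subset \Z$.
\end{lemma}

\begin{proof}(Lemma~\ref{lem:cone})
Let $\|v_0\|=1$. Choose linear coordinates $(\tau,y)\in\R\times\R^D$ in which $v_0=(1,0)$ and the unit sphere is tangent to $\{\tau=1\}$ at $v_0$. Let $(h,u)$ be the dual coordinates, let $U$ be the projection of the dual unit ball to the $u$-space, and let $h=1-f(u)$ be the upper boundary of that ball. Then
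\begin{equation}\label{eq:dual}
\|(\tau,y)\|=\max_{u\in U}\big(\tau(1-f(u))+\ip{u}{y}\big)\qquad\text{for }\tau\ge0 .
\end{equation}
The function $f$ is convex, has minimum $f(0)=0$, and has a positive definite Hessian there. After a linear change of $y$ we may assume that $f=Q+O(|u|^3)$.

Apply Lemma~\ref{lem:layers}, and form the layered graph with letters $M_t$ and weights $b_{t,m}=T+a_{t,m}$, so that $h_t=T-F_t$. Place the vertex $(t,y)$ at $(tT,y)$. If $p,q$ are vertices with $q-p=(nT,y)$, $n\ge0$, then for $u\in U$,
\begin{equation}\label{eq:increment}
\Phi_u(q)-\Phi_u(p)=nT(1-g(u))+\ip{u}{y}+O(1).
\end{equation}
We take $T>1$ so large that the increments $T-F_t(u)+\ip{m}{u}$ are positive for all $u\in U$. By Observation~\ref{obs:potential}, $\Phi_u$ then changes along each edge, in either direction, by at most its weight. Since $g\le f$, equations \eqref{eq:dual} and \eqref{eq:increment} show that the network is sound.

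Choose $\rho,\beta>0$ so that $g=f$ for $|u|\le\rho$, and $f\ge2\beta$ for $|u|=\rho$. We show that the cone $\{|y|<\beta\tau/\rho\}$ is covered. After rounding, we are given a vertex $p$ and a lattice vector $(nT,y)$ with $\rho|y|\le\beta nT+O(1)$, and we may assume that $n$ is large. Let $I$ index the $n$ layers that follow $p$. The concave function
\[G(u)=\ip{u}{y}-\sum_{t\in I}F_t(u)\]
satisfies $G(0)=O(1)$, and $G(u)\le-\beta nT+O(1)$ for $|u|=\rho$. So it attains its maximum at some $|u|<\rho$. For this $u$, the vector $y$ lies in the Minkowski sum, over $t\in I$, of the convex hulls of the $u$-optimal letters of $M_t$.

The Shapley--Folkman lemma \cite{St} says that a point of a Minkowski sum of convex hulls of sets in $\R^D$ has a representation in which all but at most $D$ summands belong to the sets themselves. Hence there is a word of $u$-optimal letters with $\sum_{t\in I}m_t=y+O(1)$. By Observation~\ref{obs:potential}, \eqref{eq:increment} and \eqref{eq:dual}, the corresponding path from $p$ weighs
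\[nT(1-f(u))+\ip{u}{y}+O(1)\le\|(nT,y)\|+O(1).\qedhere\]
\end{proof}

To prove Lemma~\ref{lem:layers} we write $g$ as an average of translates of a few piecewise linear functions, and then sample the translates. A {\em kernel} is a continuous function on $\R^D$ that is linear on each chamber of the arrangement $\{\ell=0\}$, $\ell\in\cL$.

\begin{lemma}\label{lem:sampling}
Let $K$ be a kernel, and let $\mu$ be a probability measure on a cube in $\R^D$ whose density lies between two positive constants. There are points $c_t$, $t\in\Z$, in the cube such that for all $u\in\R^D$ and all finite intervals $I\subset\Z$,
\[\sum_{t\in I}K(u-c_t)=|I|\int K(u-c)\,d\mu(c)+O(1).\]
\end{lemma}

\begin{proof}(Lemma~\ref{lem:layers})
We choose a small $0<\eta\le\frac14$ and then a much smaller $\delta>0$. Until the last step, implicit constants do not depend on $\eta$ or $\delta$.

{\bf 1.} We define $g$. Let
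\[g_0(u)=(1-\eta)\sum_{\ell\in\cL}\Big(\int_{-2\delta}^{2\delta}|\ell(u)-r|\,dr-4\delta^2\Big).\]
Each term in the sum equals $\ell(u)^2$ if $|\ell(u)|\le2\delta$, and is always at most $\min(\ell(u)^2,4\delta|\ell(u)|)$. So $g_0=(1-\eta)Q$ on the cube $B=[-\delta,\delta]^D$. Moreover $g_0\le f$ on $U$. Indeed, $g_0\le(1-\eta)Q\le f$ on a ball around $0$ whose radius depends on $\eta$. Outside this ball the convex function $f$ is bounded away from $0$, whereas $g_0=O(\delta)$.

Fix a smooth $\chi:\R^D\to[0,1]$ that is supported in $(-1,1)^D$ and equals $1$ near $0$. Put
\[R(u)=\chi(u/\delta)\big(f(u)-g_0(u)\big),\qquad g=g_0+R.\]
Then $g\le f$ on $U$, with equality near $0$.

{\bf 2.} We decompose $g$. Consider the kernels
\[K(u)=\max\big(0,\min_i u_i\big),\qquad Z(u)=\sum_{\ell\in\cL}|\ell(u)|,\]
and the function $\sigma=\partial_1\cdots\partial_D(\partial_1+\dots+\partial_D)R$, which is supported in $B$. Since $K(u)$ is the measure of the set of $r>0$ for which $u-(r,\dots,r)$ lies in the positive orthant,
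\[\int K(u-c)\sigma(c)\,dc=\int_0^\infty\sum_i\partial_iR\big(u-(r,\dots,r)\big)\,dr=R(u).\]
On $B$ we have $f-g_0=\eta Q+O(|u|^3)$. So the function $v\mapsto R(\delta v)$ has derivatives of order $D+1$ of size $O((\eta+\delta)\delta^2)$. Thus $|\sigma|\le\varepsilon$, where $\varepsilon=C(\eta+\delta)\delta^{1-D}$ for a constant $C$.

The kernels $Z+K$ and $Z-K$ have integer gradients, and both are convex, because across a wall $\{\ell=0\}$ the gradient of $Z$ jumps by $2\ell$ and that of $K$ by $0$ or $\pm\ell$. We write
\[R(u)=\sum_{\pm}\int_B\Big(\varepsilon\pm\frac{\sigma(c)}2\Big)(Z\pm K)(u-c)\,dc-2\varepsilon\int_BZ(u-c)\,dc.\]
The last integral equals $\sum_\ell\int_{-2\delta}^{2\delta}|\ell(u)-r|\,p_\ell(r)\,dr$, where $p_\ell\le(2\delta)^{D-1}$ is the density of the image under $\ell$ of Lebesgue measure on $B$. For small $\eta$ and $\delta$ we have $2\varepsilon p_\ell\le\frac12$. Altogether,
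\begin{equation}\label{eq:mixture}
\begin{split}
g(u)+4(1-\eta)|\cL|\delta^2={}&\sum_{\pm}\int_B\Big(\varepsilon\pm\frac{\sigma(c)}2\Big)(Z\pm K)(u-c)\,dc\\
&+\sum_{\ell\in\cL}\int_{-2\delta}^{2\delta}\big(1-\eta-2\varepsilon p_\ell(r)\big)\,|\ell(u)-r|\,dr .
\end{split}
\end{equation}
The densities in the first sum lie in $[\varepsilon/2,3\varepsilon/2]$, and those in the second in $[\frac14,1]$. Let $\lambda_k$ be the masses of these $|\cL|+2$ densities. Their sum is $\Theta(\delta)$, and we let $T=1/\sum_k\lambda_k$, which tends to infinity as $\delta\to0$.

Every function $(Z\pm K)(u-c)$ or $|\ell(u)-r|$ that occurs in \eqref{eq:mixture} is a maximum of affine functions of $u$, with slopes in a fixed finite subset of $\Z^D$ and constant terms $O(\delta)$. This remains true if we subtract $4T(1-\eta)|\cL|\delta^2=O(\delta)$ from it. So for small $\delta$ the resulting functions have the form required of $F_t$.

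{\bf 3.} We sample. Apply Lemma~\ref{lem:sampling} to each integral in \eqref{eq:mixture}, with its density normalized. For the second sum we use the lemma in dimension $1$. Merge the resulting sequences by placing the $j$-th term of the $k$-th sequence at time $j/\lambda_k$, breaking ties arbitrarily. Any $n$ consecutive terms of the merged sequence contain $nT\lambda_k+O(1)$ consecutive terms of the $k$-th sequence. Let $F_t$ be the $t$-th function minus $4T(1-\eta)|\cL|\delta^2$. Since $U$ is bounded, the lemma follows from \eqref{eq:mixture}.
\end{proof}

It remains to prove Lemma~\ref{lem:sampling}. We use repeated halving, a standard technique in discrepancy theory (e.g., \cite{Ma}), together with the vector form of the Beck--Fiala theorem.

\begin{theorem}[\cite{BF}]\label{thm:BF}
If $v_1,\dots,v_n\in\R^N$ satisfy $\|v_i\|_1\le A$, then $\|\sum_i\pm v_i\|_\infty\le2A$ for some choice of signs.
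\end{theorem}

\begin{proof}(Lemma~\ref{lem:sampling})
Cut the cube into two boxes of equal measure by a hyperplane orthogonal to the first axis. Cut each of these in the same way along the second axis, and continue cyclically. After $k$ rounds there are $2^k$ {\em boxes of level $k$}, each of measure $2^{-k}$. By the bounds on the density, every cut divides a side in a bounded ratio. So the boxes of level $k$ have diameter $O(2^{-\gamma k})$ for some $0<\gamma\le1$. A {\em $k$-sample} consists of one point from each box of level $k$. Let $J=|\cL|$.

\begin{claim}
Every $(k+1)$-sample can be split into two $k$-samples $A,A'$ such that for all $u$,
\[\Big|\sum_{c\in A}K(u-c)-\sum_{c\in A'}K(u-c)\Big|\le\varepsilon_k,\qquad\text{where }\ \varepsilon_k=O\big((k+1)^{2J}2^{-\gamma k}\big).\]
\end{claim}

To see this, let $h=4^{-k}$ and round $u$ and all the points to $h\Z^D$. Since $K$ is Lipschitz, this changes the sums by $O(2^{-k})$. Each box of level $k$ contributes two points. Join them by a shortest path in the grid $h\Z^D$, oriented arbitrarily. It has $O(2^{-\gamma k}/h)$ steps. A splitting amounts to a choice of sign for each path, and the difference to be bounded is the signed sum of the increments of $K(u-\cdot)$ over all the steps.

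No form $\ell(u-\cdot)$ changes sign in the interior of a step. Consider a step in direction $\pm e_i$ with midpoint $z$. Its increment is therefore $\pm h$ times a bounded number that depends only on $i$ and on the signs of $\ell(u-z)$, $\ell\in\cL$. Associate with the step the point $(2\ell(z)/h)_{\ell\in\cL}\in\Z^J$. After a translation, all these points lie in a dyadic cube of side $O(4^k)$. In this cube each point lies in $O((k+1)^J)$ {\em dyadic boxes}, i.e., products of dyadic intervals. For every $u$, the points with a given sign pattern form a product of intervals, which is a disjoint union of $O((k+1)^J)$ dyadic boxes.

Assign to each path a vector with a coordinate for every $i$ and every dyadic box. This coordinate is $h$ times the signed number of steps in direction $\pm e_i$ whose associated point lies in the box. These vectors do not depend on $u$, and their $\ell_1$ norms are $O((k+1)^J2^{-\gamma k})$. Choose the signs by Theorem~\ref{thm:BF}. For each $u$ our difference is a combination, with bounded coefficients, of $O((k+1)^J)$ coordinates of the signed sum. This proves the claim.

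Now take any $N$-sample and split it recursively. This orders its points so that every aligned block of $2^k$ terms is a $k$-sample. Let $E_k$ be the supremum of
\[\Big|\sum_{c\in A}K(u-c)-2^k\int K(u-c)\,d\mu(c)\Big|\]
over all $u$ and all such blocks $A$. We have $E_N=O(2^{N-\gamma N})$ by the bound on the diameters, and $E_k\le(E_{k+1}+\varepsilon_k)/2$ by the claim. Hence
\[E_k\le O(2^{k-\gamma N})+\sum_{j\ge k}2^{k-j-1}\varepsilon_j,\qquad\text{and so}\qquad\sum_{k\le\gamma N}E_k\le O(1)+\sum_{j\ge0}\varepsilon_j=O(1).\]
Every interval among the first $2^{\lfloor\gamma N\rfloor}$ terms is a disjoint union of aligned blocks, at most two of each size. We thus have arbitrarily long finite sequences that satisfy the required estimate with the same constant. Center them at the index $0$ and pass to a pointwise convergent subsequence.
\end{proof}

\section{Lower Bounds}\label{sec:lower}
The weights in Theorem~\ref{thm:plane} take infinitely many values. We show that they cannot all be multiples of a common unit.

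\begin{theorem}\label{thm:lower}
Let $w$ be a uniform weight function on $\Z^2$ with values in $\lambda\Z$ for some $\lambda>0$. Then
\[E(n):=\sup_{|p-q|\le n}\big|d_w(p,q)-|p-q|\big|\ge\Omega(\log n).\]
\end{theorem}

We use Schmidt's theorem \cite{Sc}: for any $N$ points in $[0,1)^2$, not necessarily distinct, some rectangle $[0,\alpha)\times[0,\beta)$ contains a number of points that differs from $N\alpha\beta$ by $\Omega(\log N)$. Its use as an obstruction to straight lattice paths goes back to the lower bounds for digital rays, see \cite{CKNT}.

\begin{proof}
Let $m=\lfloor n^{2/3}\rfloor$, and let $p_i=(0,i)$ and $q_j=(n,j)$ for $0\le i,j\le m$. By uniformity, a shortest path from $p_i$ to $q_j$ has at most $Cn$ edges. Put $E=E(Cn)+1$. It suffices to show that $E=\Omega(\log n)$, so we may assume that $n$ is large and $E\le\log n$.

Let $S(i,j)$ be the least weight of a path from $p_i$ to $q_j$ within the strip $[0,n]\times\Z$. On an unrestricted shortest path, let $q'$ be the first vertex on the right side of the strip, and $p'$ the last vertex before it on the left side. Put $A=|p_i-p'|+|q'-q_j|$. Then $A+|p'-q'|\le|p_i-q_j|+4E$. Projecting onto the nearly horizontal direction of $q_j-p_i$ gives $|p'-q'|\ge|p_i-q_j|-A/2$. So $A\le8E$. Walking along the sides of the strip to $p'$ and from $q'$, we get
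\[S(i,j)=|p_i-q_j|+O(E)=n+\frac{(i-j)^2}{2n}+O(E).\]

Within the strip, a path from $p_i$ to $q_{j+1}$ must meet a path from $p_{i+1}$ to $q_j$. Exchanging their tails shows that
\[\nu(i,j)=\big(S(i,j+1)+S(i+1,j)-S(i,j)-S(i+1,j+1)\big)/\lambda\]
is a non-negative integer. For $k,l\le m$ the sum telescopes:
\[\sum_{0\le i<k}\ \sum_{0\le j<l}\nu(i,j)=\frac{S(0,l)+S(k,0)-S(0,0)-S(k,l)}{\lambda}=\frac{kl}{\lambda n}+O(E).\]
Place $\nu(i,j)$ points at $(i/m,j/m)$ for $0\le i,j<m$. Their number is $N=\Theta(n^{1/3})$, and every rectangle $[0,\alpha)\times[0,\beta)$ contains $N\alpha\beta+O(E)$ of them. Schmidt's theorem yields $E=\Omega(\log n)$.
\end{proof}

\section{Open Questions}
The proof of Theorem~\ref{thm:lower} relies on planarity. So the following well-known problem (see \cite{Be,BI}) is not resolved here.

\begin{open}
Is there a graph of bounded degree with edges of unit length at finite Gromov--Hausdorff distance from $\R^2$?
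\end{open}

\begin{open}
What is the smallest error that can be achieved on $\Z^2$ with finitely many different weights?
\end{open}

Smoothness and curvature were used to obtain the decomposition \eqref{eq:mixture}. We do not know whether they are needed.

\begin{open}
Does Theorem~\ref{thm:high} hold for every norm on $\R^d$?
\end{open}

\end{document}
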